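# No small supercritical solitary water waves with weak surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every Bond number in $(0,1/3)$, the two-dimensional Euler equations have no small-amplitude solitary wave with Froude number $F\ge1$. This was known only for Bond numbers close to $1/3$. We assume no symmetry, decay rate or number of crests. We also prove an exponentially small lower bound for the ripples of generalized solitary waves. The proof passes to an inner equation at the complex singularity of the KdV soliton. After a change of unknown, all nonlinear terms in the Borel transform of that equation are positive.

## 1. Introduction

In units where the undisturbed stream has depth and speed one, a steady irrotational gravity–capillary wave solves

$$
\begin{cases}
\Delta\psi=0 & \text{in } 0<Y<1+\eta(X),\\
\psi=0 & \text{on } Y=0,\\
\psi=1,\quad \tfrac12|\nabla\psi|^2+\alpha\eta-\beta\dfrac{\eta_{XX}}{(1+\eta_X^2)^{3/2}}=\tfrac12 & \text{on } Y=1+\eta(X).
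\end{cases}\tag{1}
$$

Here $\alpha=F^{-2}$ and $\beta=bF^{-2}$, where $F$ is the Froude number and $b$ the Bond number. A *wave* is a solution with $\eta\in C_b^2(\mathbb R)$, $\inf\eta>-1$ and $\psi$ bounded.

For $0<b<1/3$ and $F$ slightly above $1$, define $\omega>0$ and the small number $\varepsilon>0$ by

$$
\omega\coth\omega=\alpha+\beta\omega^2,\qquad \varepsilon\cot\varepsilon=\alpha-\beta\varepsilon^2 .
$$

Thus $\varepsilon^2\sim(F^2-1)/(\frac13-b)$. The Korteweg–de Vries equation predicts a solitary wave $\eta\approx(F^2-1)\operatorname{sech}^2(\varepsilon X/2)$. However, capillary ripples of wave number $\omega$ travel at the same speed. Whether (1) has true solitary waves in this regime has been in question at least since the computations of Hunter and Vanden-Broeck [9].

### Previous results

- Beale [4], Sun [15], and Iooss and Kirchgässner [10] constructed *generalized* solitary waves, which tend to periodic ripples at infinity.
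- Sun and Shen [17] and Lombardi [13, 14] showed that the ripples can be exponentially small, of size $O(e^{-s\omega/\varepsilon})$ with $s<\pi$. Lombardi [14] also proved that one-loop homoclinic orbits fail to persist in generic systems with this resonance. That does not decide the question for a given equation.
- Sun [16] proved non-existence of true solitary waves for $F$ near $1$ and **$b$ sufficiently close to $1/3$**. To my knowledge this is the best previous result for (1). It is sometimes quoted without the restriction on $b$. For its range see [5] and [11, §1.1]; the latter states that "for $b$ not close to $1/3$ the problem remains fully open".
- Formal asymptotics [19] and numerics [5] support non-existence away from $1/3$.

Model equations do not settle the matter. Amick and McLeod [1] proved non-existence for the simplest fifth-order KdV equation. In another fifth-order model derived from (1), the relevant Stokes constant has zeros, and solitary waves bifurcate from them [3].

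### New results

**Theorem 1.** *Let $J\subset(0,1/3)$ be compact and $F_0>1$. There is $\delta>0$ with the following property. If $b\in J$, $1\le F\le F_0$, and a wave satisfies $\|\eta\|_{C^1}\le\delta$ and $\eta(X)\to0$ as $X\to-\infty$ or as $X\to+\infty$, then $\eta\equiv0$.*

**Theorem 2.** *Let $J\subset(0,1/3)$ be compact and $K\ge1$. There is $\delta>0$ with the following property. Let $b\in J$, $1<F\le1+\delta$ and $r\ge0$. If a wave satisfies $\|\eta\|_{C^1}\le\delta$ and*

$$
\sup|\eta|\ge\frac{\varepsilon^2}{K},\qquad |\eta(X)|\le\frac{K\varepsilon^2}{(1+\varepsilon|X|)^2}+r\quad(X\in\mathbb R),\tag{2}
$$

*then $r\ge\delta e^{-\pi\omega/\varepsilon}$.*

Theorem 1 settles the small-amplitude problem on the whole interval $0<b<1/3$. It also excludes asymmetric waves, multi-crested waves, and waves that are flat at only one end. Theorem 2 bounds the ripples of a generalized solitary wave from below, with the exponent that the known upper bounds approach. The constant $\delta$ is not explicit, and nothing is claimed about waves of large amplitude.

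### Method

We use the idea developed by Baldomá and Martín [2] for area-preserving maps, following Lazutkin. Near a complex singularity of the approximate separatrix, a difference equation is replaced by an *inner equation* with no small parameter. The inner equation has stable and unstable solutions, defined in a right and a left sector, and their difference governs the splitting. Sun [16] also works near the singularity, using a fourth-order ODE.

We write (1) exactly as a differential–difference equation (§2). A solitary wave would produce one inner solution that is both stable and unstable, and so decays in an entire half-plane (§§5–6). The main new step, Theorem 3, is that no such solution exists for any $\beta\in(0,1/3)$.

Positivity in the Borel plane has been used for maps by Hakim and Mallick [8], Suris [18], and Gelfreich and Sauzin [7]. For water waves it appears after a substitution suggested by Crapper's exact capillary waves [6]. We also use Lewy's reflection argument [12] and an elementary form of the centre-manifold decomposition of [10]. Both are proved below.

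## 2. A differential–difference equation

For a wave, Schauder estimates, Hopf's lemma and the maximum principle show that $\nabla\psi$ is bounded and $\inf\psi_Y>0$. The complex potential $w=x+i\psi$ therefore maps the fluid conformally onto the strip $0<\operatorname{Im}w<1$. Let $X+iY=f(w)$ be its inverse and put $g=\log f'$. By reflection in the bottom, $g$ is bounded and holomorphic in $|\operatorname{Im}w|<1$, continuous on the closure, and real on $\mathbb R$.

Write $g_z(\psi)=g(z+i\psi)$ for $|\psi|\le1$. Let $\|g_z\|$ be its supremum norm, and let $\langle v\rangle=\frac12\int_{-1}^1v\,d\psi$. Set

$$
\tau(z)=\frac{g(z+i)+g(z-i)}2,\qquad \theta(z)=\frac{g(z+i)-g(z-i)}{2i},\qquad \eta(z)=\langle e^{g_z}-1\rangle .
$$

For real $z=x$, the surface speed, inclination and elevation are $e^{-\tau}$, $\theta$ and $\eta$. The curvature is $e^{-\tau}\theta'$. Bernoulli's condition becomes

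$$
\beta\theta'+\sinh\tau=\alpha\eta e^\tau. \tag{3}
$$

Let $\Sigma_T=\{0\le\operatorname{Im}z\le T\}$. A *solution on $\Sigma_T$* is a bounded continuous function $g$ on $-1\le\operatorname{Im}w\le T+1$, holomorphic inside, such that $\theta$ is $C^1$ and (3) holds along each horizontal line of $\Sigma_T$. A wave gives a solution on $\Sigma_0=\mathbb R$.

For holomorphic $v$, Cauchy's theorem gives $\partial_z\langle v_z\rangle=(v(z+i)-v(z-i))/2i$. Hence

$$
\eta'=e^\tau\sin\theta. \tag{4}
$$

The same identity shows that the *flow force*

$$
S=\langle\cosh g_z-1\rangle-\tfrac\alpha2\eta^2+\beta(1-\cos\theta) \tag{5}
$$

is constant, since $S'=\sin\theta\,(\sinh\tau-\alpha\eta e^\tau+\beta\theta')=0$.

Put $D=-i\partial_z$. Along horizontal lines, in the sense of tempered distributions,

$$
g_z(\psi)=E_\psi(D)\tau,\quad E_\psi(k)=\frac{e^{-\psi k}}{\cosh k},\qquad \theta'=-D\tanh D\,\tau,\qquad \langle g_z\rangle=\frac{\tanh D}{D}\tau .
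$$

So (3) reads

$$
\ell(D)\tau=N:=\alpha\big(\eta e^\tau-\langle g_z\rangle\big)-(\sinh\tau-\tau), \tag{6}
$$

where

$$
\ell(k)=1-\Big(\frac\alpha k+\beta k\Big)\tanh k
=k\tanh k\,\Big(\frac{1-\alpha}{k^2}+\sum_{j\ge1}\frac2{k^2+j^2\pi^2}-\beta\Big).
$$

Let $\alpha\le1$ and $0<\beta<1/3$. The last bracket is positive for small $k>0$, has negative derivative, and tends to $-\beta$. Thus $\ell$ has exactly one positive zero $\omega$, which is simple. If $\alpha=1$, then $\ell(k)=(\frac13-\beta)k^2+O(k^4)$.

## 3. The inner equation

The inner equation is (3) with $\alpha=1$.

**Theorem 3.** *Let $\alpha=1$, $0<\beta<1/3$ and $c>0$. Equation (3) has no solution $G$ that is holomorphic in an upper half-plane and satisfies $G(\zeta)=-c\zeta^{-2}+O(|\zeta|^{-3})$ there.*

**Proof.** *The Borel transform.* For $v$ holomorphic and $O(|\zeta|^{-2})$ in some upper half-plane, put

$$
\hat v(k)=\mathcal B[v](k)=\frac1{2\pi}\int_{\operatorname{Im}\zeta=y}v(\zeta)e^{-ik\zeta}\,d\zeta .
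$$

This is continuous in $k$ and independent of large $y$. Letting $y\to\infty$ shows that it vanishes for $k\le0$. The usual Fourier rules give

$$
\mathcal B[v_1v_2](k)=\int_0^k\hat v_1(s)\hat v_2(k-s)\,ds,\qquad \mathcal B[Dv]=k\hat v,\qquad \mathcal B[v(\cdot+i\psi)]=e^{-\psi k}\hat v .
$$

For $k>0$ we have $\mathcal B[-\zeta^{-2}]=k$. If $v=O(|\zeta|^{-3})$, the choice $y=1/k$ gives $\hat v=O(k^2)$ as $k\downarrow0$.

A convergent power series $P(v)$ with $P(0)=0$ converges in $L^1$ on a high line, so it can be transformed termwise. Consequently:

(∗) If $P$ has nonnegative coefficients and $\hat v\ge0$ on $[0,k_1]$, then $\mathcal B[P(v)]\ge0$ on $[0,k_1]$.

*The substitution.* Suppose $G$ exists, and define $\tau,\theta,\eta$ from it. Put

$$
u=\tanh(\tau/2),\qquad G_+(\zeta)=G(\zeta+i)=\tau+i\theta .
$$

Then $\theta'=DG_+-D\tau$, and

$$
(1-u^2)\sinh\tau=2u,\qquad(1-u^2)e^\tau=(1+u)^2,\qquad(1-u^2)D\tau=2Du .
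$$

Multiplying (3) by $1-u^2$ gives

$$
2u-2\beta Du=(\eta-\beta DG_+)+(2u+u^2)\eta+\beta u^2DG_+ . \tag{7}
$$

We have $\hat\tau=\cosh k\,\hat G$, $\mathcal B[DG_+]=ke^{-k}\hat G$ and $\hat\eta=\frac{\sinh k}{k}\mathcal B[e^G-1]$. Therefore

$$
\mathcal B[\eta-\beta DG_+]=\mu\hat\tau+\frac{\sinh k}k\mathcal B[e^G-1-G],\qquad
\mu(k)=\frac{k^{-1}\sinh k-\beta ke^{-k}}{\cosh k}.
$$

For $k>0$ we have $\mu>0$, because $k^{-1}\sinh k>1>\beta ke^{-k}$. Also $e^{-k}/\cosh k=1-\tanh k$, so $1-\beta k-\mu=\ell$. The transform of (7) is therefore

$$
2\ell\,\hat u=\mu\,\mathcal B[\tau-2u]+\frac{\sinh k}{k}\mathcal B[e^G-1-G]+\mathcal B[(2u+u^2)\eta]+\beta\,\mathcal B[u^2DG_+]. \tag{8}
$$

*Positivity.* We have $\hat u=ck/2+O(k^2)$. Let $k_1\in(0,\omega]$ be maximal such that $\hat u>0$ on $(0,k_1)$.

The series $\tau-2u=2(u^3/3+u^5/5+\cdots)$ has nonnegative coefficients. By (∗), the functions $\hat\tau$, $\hat G$, $\hat\eta$ and $\mathcal B[DG_+]$ are, in turn, positive on $(0,k_1)$. At $k_1$, every term on the right of (8) is thus nonnegative, and $\mathcal B[u\eta](k_1)>0$. Hence

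$$
\ell(k_1)\hat u(k_1)>0 .
$$

In particular $k_1<\omega$ and $\hat u(k_1)>0$.

To contradict maximality, it remains to see that $\hat u$ is real just beyond $k_1$. Let $q(k)$ be the supremum of $|\operatorname{Im}\hat u|$ on $[0,k]$, so $q(k_1)=0$. The function $\overline{G(-\bar\zeta)}$ also solves (3), and its transforms are the complex conjugates of those above. Subtract the two versions of (8), expressing all terms through $\hat u$. Each term on the right is a series of convolutions of at least two factors. These series converge factorially on bounded intervals. Since $\ell(k_1)\ne0$, we get $q(k)\le C\int_{k_1}^kq$ for $k$ slightly above $k_1$. So $q=0$ there, and $\hat u$ remains positive beyond $k_1$, a contradiction. ∎

## 4. Small solutions

We prove Theorems 1 and 2 by contradiction, along sequences of waves with $\|\eta\|_{C^1}\to0$ and

$$
(\alpha,\beta)\to(\alpha_*,\beta_*)\in(0,1]\times(0,\tfrac13).
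$$

We suppress the index and freely discard finitely many terms. Constants are uniform along the sequence, and $o(1)$ terms tend to zero along it, uniformly in $x$.

Fix $\kappa\in(0,1/5)$ so small that, at the limiting parameters and in $|\operatorname{Im}k|\le5\kappa$:

- $\ell$ has only real zeros;
- $1+\beta k\tanh k$ and $\ell+ik^{-1}\tanh k$ have no zeros.

This is possible because the last two functions have no real zeros and all three grow linearly.

Let $\mathcal M$ be the class of symbols holomorphic in $|\operatorname{Im}k|<4\kappa$ and bounded there by $C/(1+|k|)$. By Plancherel's theorem, the kernel $\check\sigma$ of $\sigma\in\mathcal M$ satisfies $e^{3\kappa|t|}\check\sigma\in L^2$. Thus

$$
|\sigma(D)v(x)|\le C\sup_te^{-2\kappa|t|}|v(x+t)|,\qquad \|\sigma(D)v\|_\infty\le C\sup_x\|v\|_{L^2(x,x+1)}. \tag{9}
$$

The symbols $E_\psi$ are uniformly bounded in this strip. We write

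$$
v^\#(z)=\sup_{t\in\mathbb R}e^{-\kappa|t|}|v(z+t)|,\qquad n(z)=\sup_{t\in\mathbb R}e^{-\kappa|t|}\|g_{z+t}\|,
$$

and note that $v^{\#\#}=v^\#$.

**Lemma 4.** *If a wave has $s=\|\eta\|_{C^1}$ small, then $n\le C\eta^\#$ on $\mathbb R$. In particular, $dX/dx=e^\tau\cos\theta\in[\frac12,2]$ on the surface.*

**Proof.** The maximum principle gives $|\operatorname{Im}g|\le s$. Hence $|g'(x+i\psi)|\le Cs/(1-|\psi|)$ and

$$
|g(x+i\psi)-g(x)|\le -Cs\log(1-|\psi|).
$$

It follows that $1+\eta=\langle e^{g_x}\rangle=e^{g(x)}(1+O(s))$, so $g=O(s)$ on $\mathbb R$.

Poisson's formula for $\operatorname{Re}\cosh2g$ gives

$$
\int_{\mathbb R}\tfrac12\operatorname{sech}(\pi t/2)\,(\cosh2\tau\cos2\theta)(x+t)\,dt=\cosh 2g(x)=1+O(s^2).
$$

The kernel has mass one and $|\theta|\le s$, so $\|\sinh\tau\|_{L^2(x,x+1)}=O(s)$. By (3),

$$
(1+\beta D\tanh D)\tau=\tau+\sinh\tau-\alpha\eta e^\tau .
$$

Now (9) gives $\|\tau\|_\infty=O(s)$, and hence $\|g\|_\infty=O(s)$.

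Finally,

$$
\big(\ell(D)+iD^{-1}\tanh D\big)\tau=N+i\langle g_x\rangle=i\eta+O(\|g_x\|^2).
$$

Apply (9) with the symbols $E_\psi/(\ell+ik^{-1}\tanh k)$. This gives $n\le C\eta^\#+Csn$, and the last term can be absorbed. ∎

### Long-wave and ripple coordinates

Suppose $\alpha_*=1$ and put $\gamma=\frac13-\beta_*$. By Rouché's theorem, the zeros of $\ell$ in the strip are $\pm\omega$ and $\pm i\varepsilon$. Here $\varepsilon\to0$ and $1-\alpha=O(\varepsilon^2)$; we allow $\varepsilon=0$.

As a function of $k^2$, $\ell$ has simple zeros. So there are real $a,a_1$, with $a\to1/\gamma$, such that

$$
\frac1\ell-\frac a{k^2+\varepsilon^2}-\frac{a_1}{\omega^2-k^2}\in\mathcal M .
$$

For a small solution on $\Sigma_T$ define

$$
A=\frac{a\,\ell(D)}{D^2+\varepsilon^2}\tau,\qquad B=\frac{a_1\ell(D)}{\omega^2-D^2}\tau,
$$

$$
U=(A,A',B,B'),\qquad Z=(\omega^2|B|^2+|B'|^2)^{1/2}.
$$

Both symbols belong to $\mathcal M$, and (6) gives

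$$
A''=\varepsilon^2A-aN,\qquad B''=-\omega^2B+a_1N. \tag{10}
$$

The vector $U$ is continuous on $\Sigma_T$ and holomorphic inside, so (10) can be integrated along paths in $\Sigma_T$. For a wave, $U$ is real on $\mathbb R$. Put

$$
(\Phi U)(\psi)=\frac{A\cos\varepsilon\psi+iA'\varepsilon^{-1}\sin\varepsilon\psi}{\cos\varepsilon}+\frac{B\cosh\omega\psi+iB'\omega^{-1}\sinh\omega\psi}{\cosh\omega}.
$$

**Lemma 5.** *For a small solution on $\Sigma_T$,*

$$
|U|\le Cn,\qquad \|g_z-\Phi U(z)\|\le Cn^2,\qquad n\le C|U|, \tag{11}
$$

$$
|N-\tfrac32A^2|\le C\big(\varepsilon^2n^2+|A'|^2+nZ+n^3\big). \tag{12}
$$

**Proof.** The first bound follows from (9), (10) and interpolation on unit intervals.

Let $p_\psi$ and $q_\psi$ be the linear interpolants of $E_\psi$ at $\pm i\varepsilon$ and at $\pm\omega$, respectively. The function

$$
\sigma_\psi=\frac{E_\psi}{\ell}-\frac{a\,p_\psi}{k^2+\varepsilon^2}-\frac{a_1q_\psi}{\omega^2-k^2}
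$$

has only removable singularities. By the maximum principle near them, it lies in $\mathcal M$ uniformly in $\psi$ and $\varepsilon$. Multiplying by $\ell$ and applying the result to $\tau$ gives

$$
g_z(\psi)=p_\psi(D)A+q_\psi(D)B+\sigma_\psi(D)N=(\Phi U)(\psi)+\sigma_\psi(D)N .
$$

Since $|N|\le C\|g_z\|^2$, the second bound follows from (9).

For the third, let $s=\sup|g|$. Then $|N(z+t)|+n(z+t)^2\le Cs\,n(z)e^{\kappa|t|}$ for real $t$. The linear flow of (10) grows at most like $Ce^{\kappa|t|/2}$. Variation of constants and the second bound give

$$
\|g_{z+t}\|\le C\big(|U(z)|+s\,n(z)\big)e^{\kappa|t|}.
$$

Thus $n\le C|U|+Csn$, which proves the third bound.

Finally, $N=\alpha(\frac12\langle g_z^2\rangle+\tau\langle g_z\rangle)+O(n^3)$ and $g_z=A+iA'\psi+O(\varepsilon^2n+Z+n^2)$. The mixed terms $AA'$ vanish by parity in $\psi$. This gives (12). ∎

### Analytic continuation

**Lemma 6.** *There are $s_0>0$ and $C_0\ge1$, independent of $T$, with the following property. A solution on $\Sigma_T$ with $\sup|g|\le s_0$ extends to a solution on $\Sigma_{T+1}$, and $\|g_{z+it}\|\le C_0\|g_z\|$ for $\operatorname{Im}z=T$ and $0\le t\le1$.*

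**Proof.** In the strip $T\le\operatorname{Im}z\le T+1$, the function $p(z)=g(z-i)$ is already known. On the lower edge $\tau=p+i\theta$, so (3) and (4) say

$$
\beta\theta'=\alpha\eta e^{p+i\theta}-\sinh(p+i\theta),\qquad \eta'=e^{p+i\theta}\sin\theta .
$$

Start at any $z_0$ on this edge. For small $s_0$, Picard iteration solves this system on the part of the strip where $|z-z_0|\le2$. The solution is continuous, and holomorphic inside. By uniqueness along segments, these local solutions agree with the given one on the edge and with each other. Gronwall's inequality bounds the solution on $[z_0,z_0+i]$ by $C\|g_{z_0}\|$.

Define $g(z+i)=p(z)+2i\theta(z)$. By Morera's theorem this continues $g$ holomorphically. The continued $\eta$ equals $\langle e^{g_z}-1\rangle$, because the two functions have the same derivative and agree on the edge. Hence (3) holds. ∎

## 5. Proof of Theorem 2

Suppose the theorem is false. Then there is a sequence as in §4, satisfying (2), with $\alpha_*=1$, $\varepsilon>0$ and

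$$
\nu:=re^{\pi\omega/\varepsilon}\to0 .
$$

Enlarging $r$, we may assume $r>0$. We will continue $g$ to within a bounded distance of the pole $i\pi/\varepsilon$ of

$$
A_0=\frac4{aW_0^2},\qquad W_0(z)=\frac2\varepsilon\cosh\frac{\varepsilon z}2 .
$$

For $z=x+iy$ with $0\le y\le\pi/\varepsilon-1$, put

$$
h=\frac\pi\varepsilon-y,\qquad d=|x|+h,\qquad R=re^{\omega y}=\nu e^{-\omega h},\qquad m=d^{-2}+R .
$$

The weight $m$ increases with $y$, and $m^\#\le Cm$. Also

$$
|W_0|^2=\frac4{\varepsilon^2}\Big(\sinh^2\frac{\varepsilon x}2+\sin^2\frac{\varepsilon h}2\Big)\ge\frac{d^2}C. \tag{13}
$$

**Normalization on the real axis.** Choose $x=0$ at the surface point $X=0$. By (2) and Lemmas 4 and 5, $n+|U|\le Cm\le C\varepsilon^2$ on $\mathbb R$. Then (10) gives $|A''|\le C\varepsilon^2m$. Interpolating on intervals of length $1/\varepsilon$, we obtain

$$
n+|U|\le Cm,\qquad |A'|\le C\varepsilon m\qquad\text{on }\mathbb R. \tag{14}
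$$

For $|x|\ge r^{-1/2}$ we have $Z\le Cr$. Integrating the equation for $B$ inward from there gives $Z\le C\varepsilon^3$ on $\mathbb R$. So $\eta=A+O(\varepsilon^3)$. By (2) and (14), $|A|$ attains its maximum, which is at least $\varepsilon^2/2K$, at a point with $|x|\le C/\varepsilon$.

Translate this point to $0$. Then (14) persists with a larger constant, and

$$
A'(0)=0,\qquad |A(0)|\ge\varepsilon^2/2K. \tag{15}
$$

**Lemma 7.** *There is $M_0\ge1$ such that, for every $M\ge1$, there is $\rho\ge1$ for which the following holds for all late terms of the sequence. Suppose $g$ extends to a solution on $\Sigma_T$, where $0<T\le\pi/\varepsilon-\rho$, and $\|g_z\|\le Mm$ there. Then $\|g_z\|\le M_0m$ on $\Sigma_T$. Moreover,*

$$
|g(z)-A_0(z)|\le C_M(d^{-4}+R)\qquad\text{if } z\in\Sigma_T,\ |x|\le1/\varepsilon,\ Rd^2\le1. \tag{16}
$$

**Proof.** In this proof, constants $C$ are independent of $M$, while constants in $O(\cdot)$ may depend on $M$. Neither depends on $\rho$ or $T$. Put $\lambda=\varepsilon+1/d$. By taking $\rho$ large and discarding early terms, we make $\lambda$ and $\nu$ as small as we wish in terms of $M$. In particular Lemma 5 applies, with $n+|U|=O(m)$ and $|N|\le CM^2m^2$.

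Let $L=R^{-1/2}=\nu^{-1/2}e^{\omega h/2}$. For small $\nu$ we have $L\ge2h$ and $dL/dh\ge2$. Set

$$
\Omega=\{z\in\Sigma_T: d\le L\}.
$$

Thus $m\le2d^{-2}$ in $\Omega$, and $m\le2R$ outside it. The lateral sides $\Gamma_\pm$ of $\Omega$ are the curves $x=\pm(L-h)$. On them $|dz|\le|dL|$, so

$$
\int_{\Gamma_\pm}R\,|dz|\le\nu^{1/2}.
$$

The vertical segment from $z\in\Omega$ down to $\mathbb R$ lies in $\Omega$. At distance $t$ below $z$, the values of $d$ and $R$ are $d(z)+t$ and $R(z)e^{-\omega t}$.

*Step 1: the ripple.* The functions $V_\pm=B'\pm i\omega B$ satisfy $V_\pm'=\pm i\omega V_\pm+a_1N$. If $s$ is no higher than $z$, then $|e^{\pm i\omega(z-s)}|\le R(z)/R(s)$. Integrating up either lateral side from its real endpoint, and using (14), gives

$$
Z/R\le C+O\Big(\int_{\Gamma_\pm}R\,|dz|\Big)\le C\qquad\text{on }\Gamma_\pm .
$$

Integrating horizontally inward from the nearer side then gives

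$$
Z\le CR+O(d^{-3})\qquad\text{in }\Omega. \tag{17}
$$

*Step 2: the nonlinearity.* In $\Omega$ we have $A''=O(\varepsilon^2d^{-2}+d^{-4})$. Vertical integration from (14) gives

$$
A'=O(\lambda d^{-2}). \tag{18}
$$

Put $\tilde N=N-\frac32A^2$. By (12), $\tilde N=O(\lambda^2d^{-4}+d^{-2}Z)$. By (17), this is $O(\lambda d^{-4}+Rd^{-2})$.

Repeat the horizontal integration of Step 1. This time integrate the term $e^{\pm i\omega(z-s)}A(s)^2$ by parts, using $(A^2)'=O(\lambda d^{-4})$. We obtain, in $\Omega$,

$$
Z=O(R+\lambda d^{-3}),\qquad\text{and hence}\qquad \tilde N=O(\lambda^2d^{-4}+Rd^{-2}). \tag{19}
$$

*Step 3: the core.* Let $\Omega_0=\Omega\cap\{|x|\le M/\varepsilon\}$. Here $\lambda=O(1/d)$ and $W_0=O(d)$. The quantity $H=A'^2-\varepsilon^2A^2+aA^3$ satisfies

$$
H'=-2aA'\tilde N=O(\lambda^3d^{-6}+\lambda Rd^{-4})\qquad\text{in }\Omega .
$$

At the real endpoint of $\Gamma_+$ we have $H=O(r^2)$. Integration gives $H=O(\varepsilon^8)$ on $\Omega\cap\mathbb R$. Vertical integration then gives

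$$
H=O(d^{-8}+Rd^{-5})\qquad\text{in }\Omega_0. \tag{20}
$$

With (15), this yields $aA(0)=\varepsilon^2+O(\varepsilon^4)$.

Fix $z\in\Omega_0$ and continue $W=2(aA)^{-1/2}$ along the path $0\to x\to z$. Initially $W(0)=2/\varepsilon+O(\varepsilon)$ and $W'(0)=0$. As long as $|W/W_0-1|\le\frac12$, we have $1/A=O(d^2)$. Equations (10), (19) and (20) then give

$$
W''-\frac{\varepsilon^2}4W=\Big(\frac{3H}{4A^2}+\frac{a\tilde N}{2A}\Big)W=O(d^{-3}+Rd).
$$

The function $W_0$ solves the homogeneous equation. Its Green kernel $\frac2\varepsilon\sinh\frac{\varepsilon(z-s)}2$ is $O(|z-s|)$ in $\Omega_0$.

The initial error and the horizontal leg contribute $O(\varepsilon)=O(1/d)$ to $W-W_0$. Since $Rd^2\le1$, the vertical leg contributes

$$
O\Big(\int_0^\infty t\,\big[(d+t)^{-3}+Re^{-\omega t}(d+t)\big]dt\Big)=O(1/d+Rd)=O(1/d).
$$

By (13), $W/W_0-1=O(d^{-2})$, which is less than $\frac14$ in modulus for large $\rho$. By continuity, the estimate holds along the whole path. Therefore

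$$
A=A_0+O(d^{-4}),\qquad |A|\le Cd^{-2}\qquad\text{in }\Omega_0 .
$$

Together with (19) and (11) at $\psi=0$, this proves (16).

*Step 4: the rest of $\Omega$.* Here $d\ge M/\varepsilon$. In the vertical direction, the solutions of $A''=\varepsilon^2A$ are spanned by $\cos\varepsilon y$ and $\sin\varepsilon y$. So (10) and (14) give

$$
|A(z)|\le|A(x)|+\varepsilon^{-1}|A'(x)|+C\varepsilon^{-2}M^2d^{-4}\le Cd^{-2}.
$$

With (17), (18) and Step 3, this shows that $|U|\le Cm$ throughout $\Omega$.

*Step 5: outside $\Omega$.* Descend vertically from $z$ to the first point $z_1$ on $\Gamma_\pm\cup\mathbb R$. On this segment $m\le2R$, and $|U(z_1)|\le CR(z_1)$. The linear flow of (10) over a vertical distance $t$ has norm at most $Ce^{\omega t}$. Hence

$$
|U(z)|\le CR(z)+O\Big(R(z)\int_{z_1}^zR\,|ds|\Big)\le CR(z)+O(\nu R(z))\le CR(z).
$$

Thus $|U|\le Cm$ on $\Sigma_T$. By (11), $\|g_z\|\le Cm+O(m^2)\le M_0m$, with $M_0$ independent of $M$. ∎

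**Passage to the inner equation.** Enlarge $M_0$ so that $\|g_x\|\le M_0m$ on $\mathbb R$. Take $M=C_0M_0$ and the corresponding $\rho$, large enough that $M_0m\le s_0$ whenever $h\ge\rho$.

Suppose $\|g_z\|\le M_0m$ on $\Sigma_T$ and $T+1\le\pi/\varepsilon-\rho$. Since $m$ increases upward, Lemma 6 extends $g$ to $\Sigma_{T+1}$ with the bound $Mm$. Lemma 7 restores the bound $M_0m$. By induction we reach a height $T\ge\pi/\varepsilon-\rho-1$.

The functions $\zeta\mapsto g(i\pi/\varepsilon-\zeta)$ solve (3), which is invariant under translations and under $z\mapsto-z$. On each compact subset of $\operatorname{Im}\zeta>\rho+1$, estimate (16) eventually applies. There $d\ge|\zeta|$, $R\le\nu\to0$, and

$$
A_0(i\pi/\varepsilon-\zeta)\to-4\gamma\zeta^{-2}.
$$

By Montel's theorem, a subsequence converges locally uniformly. In an upper half-plane, the limit $G$ solves (3) with parameters $(1,\beta_*)$ and satisfies

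$$
G(\zeta)=-4\gamma\zeta^{-2}+O(|\zeta|^{-4}).
$$

Since $\gamma>0$, this contradicts Theorem 3. ∎

## 6. Proof of Theorem 1

Suppose there is a sequence of nontrivial waves as in §4, each flat at one end. By Lemma 4, $\|g_x\|\to0$ at that end, so the flow force (5) vanishes. We show that this forces the wave to be a single KdV hump.

First let $\alpha_*=1$. By (11), $n$ is comparable to $|U|$. In particular, $U$ never vanishes.

**Expansion of the flow force.** The quadratic and cubic parts of (5) are

$$
S_2=\tfrac12\langle g_x^2\rangle-\tfrac\alpha2\langle g_x\rangle^2+\tfrac\beta2\theta^2,\qquad S_3=-\tfrac\alpha2\langle g_x\rangle\langle g_x^2\rangle .
$$

If $U$ solves (10) with $N=0$, then $\Phi U(x)$ is the section at $x$ of the entire function $A(w)/\cos\varepsilon+B(w)/\cosh\omega$. This function solves the linearization of (3), under which $S_2$ is conserved. So $S_2\circ\Phi$ is an invariant quadratic form of the linear system, and must have the form

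$$
S_2(\Phi U)=c_1(\varepsilon^2A^2-A'^2)+c_2Z^2 .
$$

For $U=(0,1,0,0)$ we have $\Phi U\to i\psi$, so $c_1\to\frac16-\frac{\beta_*}2=\frac\gamma2$. For $U=(0,0,1,0)$, the function $\Phi U=\cosh\omega\psi/\cosh\omega$ is real, even and nonconstant. By the strict Cauchy–Schwarz inequality, $c_2$ has a positive limit.

For our wave, $g_x=\Phi U+O(|U|^2)$ and $\Phi U=A+O(\varepsilon^2|A|+|A'|+Z)$. The bilinear form of $S_2$ satisfies $S_2(1,v)=\frac12(1-\alpha)\langle v\rangle=O(\varepsilon^2\|v\|)$. Therefore

$$
0=S=S_2(\Phi U)-\tfrac12A^3+O\big(|U|^2(\varepsilon^2|A|+A^2+|A'|+Z)\big).
$$

Since $A^2Q\le|A|^{1/2}(|A|^3+Q^2)$ for $Q\ge0$, the error is $o(1)(|A|^3+A'^2+Z^2)$. Dividing by $c_1$, we obtain, for some constant $c>0$,

$$
(1+o(1))A'^2=\varepsilon^2A^2-(a+o(1))A^3+(c+o(1))Z^2. \tag{21}
$$

In particular $Z^2\le C(A'^2+|A|^3)$, and (12) becomes

$$
N=(\tfrac32+o(1))A^2+O(|AA'|+A'^2). \tag{22}
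$$

**There is exactly one hump.** Consider a point where $|A'|\le A^2$. If $A=0$ there, then (21) gives $U=0$, which is impossible. So (21) forces $A>0$ and $\varepsilon^2\le(a+o(1))A$. By (10) and (22),

$$
A''\le(a+o(1))A^2-(\tfrac32a+o(1))A^2\le-\tfrac a4A^2<0. \tag{23}
$$

Every critical point of $A$ is thus a strict local maximum, so there is at most one. Hence $A$ has limits at $\pm\infty$, and $A'\to0$ there because $A''$ is bounded. A nonzero limit would make (23) hold on a half-line, contradicting the boundedness of $A$. So both limits vanish.

By (23), $A\not\equiv0$. After a translation, $A$ is therefore positive, increasing on $x<0$ and decreasing on $x>0$.

**The hump is the KdV soliton.** For $x\le0$, (10) gives

$$
A'(x)^2=\varepsilon^2A(x)^2-2a\int_{-\infty}^xNA'\,dt. \tag{24}
$$

By (22), $N\ge-CA'^2$. So $P(x)=\sup_{t\le x}A'(t)^2$ satisfies $P\le\varepsilon^2A^2+CAP$. The same argument applies on $x\ge0$. Hence $|A'|\le2\varepsilon A$ everywhere. In particular $\varepsilon>0$, that is, $F>1$.

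Now (22), (24) and its analogue on $x\ge0$ give

$$
N=(\tfrac32+o(1))A^2,\qquad A'^2=\varepsilon^2A^2-(a+o(1))A^3 .
$$

The reciprocal $V=1/A$ therefore satisfies

$$
V''=\varepsilon^2V-\tfrac a2+o(1),\qquad V(0)=(a+o(1))\varepsilon^{-2},\qquad V'(0)=0 .
$$

Variation of constants gives $V=(a+o(1))\varepsilon^{-2}\cosh^2(\varepsilon x/2)$, uniformly on $\mathbb R$. Since $|A'|+Z=o(1)A$, (11) yields

$$
\eta=(1+o(1))A=(\gamma+o(1))\,\varepsilon^2\operatorname{sech}^2(\varepsilon x/2).
$$

Recall that $dX/dx\in[\frac12,2]$. After a translation in $X$, the waves thus satisfy (2) with a fixed $K$ and $r=0$. This contradicts Theorem 2.

**The case $\alpha_*<1$.** Now $\pm\omega$ are the only zeros of $\ell$ in the strip. The proof of (11) and the computation of $c_2$ apply with $A$ omitted and $U=(B,B')$. They give $0=S=c_2Z^2+O(Z^3)$, with $c_2$ bounded below by a positive constant. Since $Z$ is small, $U=0$. By (11), $g\equiv0$, again a contradiction. ∎
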